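\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.4cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{te}{Theorem}[section]
\newtheorem{de}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\e}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\pf}{\noindent{\it Proof}. }

\title{\bf Whittaker functions and the endpoint\\ of the continuum directed polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
In this paper we compute the endpoint distribution of the continuum directed random polymer at an arbitrary finite time. For every point $y$, the joint Laplace transform of the partition functions of paths ending to the right and to the left of $y$ is expressed as a convergent series of contour integrals of Gamma-functions. This gives the averaged distribution of the endpoint, and also the law of the probability that the endpoint exceeds $y$ in a given environment. The proof rests on a representation of the stochastic heat equation at a fixed time in terms of a Gaussian analytic function, which we construct using $\mathfrak{gl}_n$-Whittaker functions. The two half-lines are then described by $\mathfrak{so}_{2n+1}$-Whittaker functions.
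\end{abstract}

\section{Introduction}

The continuum directed polymer is a Brownian path weighted by a space-time white noise $\xi$ \cite{AKQ2}. Suppose that the path starts at the origin and that its end at time $t$ is free. For a given noise, the endpoint then has a density proportional to the solution $Z(y)=Z(t,y)$ of the stochastic heat equation
\[
\partial_tZ=\tfrac12\partial_y^2Z+Z\xi,\qquad Z(0,\cdot)=\delta_0 .
\]
The law of a single value $Z(y)$ is known for all $t$ \cite{ACQ}, \cite{SS}. The endpoint, however, depends on the whole profile. For $t\to\infty$ it converges after rescaling to the maximizer of the Airy process minus a parabola \cite{DZ}, whose law was found by Moreno Flores, Quastel and Remenik \cite{MQR} and by Schehr \cite{Sch}.

To our knowledge the problem at finite $t$ has remained open. Dotsenko \cite{Do} reduced it to the joint law of the two half-line integrals of $Z$, and treated this law by replicas in the limit $t\to\infty$. Maes and Thiery \cite{MT} obtained the midpoint distribution in the stationary regime by linear response. For the sum of the two integrals there is a replica calculation by Le Doussal and Calabrese \cite{LC}. The moments of one integral were computed by Ortmann, Quastel and Remenik \cite{OQR}, but their generating series diverges. On the lattice, Bisi and Zygouras \cite{BZ} expressed the separate laws of the point-to-line and point-to-half-line partition functions of the log-gamma polymer through $\mathfrak{so}_{2n+1}$-Whittaker functions.

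In this paper we obtain the joint Laplace transform of $\int_y^\infty Z$ and $\int_{-\infty}^yZ$ for all $t>0$ and all real $y$. The two half-lines are treated separately. We show that the correlation of any functional of the right half of the profile with any functional of the left half is a scalar product in the $L^2$-space of a Gaussian analytic function with covariance $\log\Gamma(z+\bar w)$. In finite rank this is a restatement of the Bump--Stade formula. The vector attached to a half-line integral is computed by the Ishii--Stade formula \cite{IS}, which was brought into polymer theory in \cite{BZ}.

The resulting integrals involve the kernel of the dual Baxter operator of Gerasimov, Lebedev and Oblezin \cite{GLO}. To let the rank tend to infinity we convert them into Fredholm determinants. Conversions of this kind go back to Borodin, Corwin and Remenik \cite{BCR}; the version needed here extends the log-gamma formula of Imamura, Mucciconi and Sasamoto \cite{IMS} to general weights. The use of auxiliary Gaussian fields to separate pair interactions is Korepin's method of dual fields \cite{Ko}, and contours depending on the outer variables appear in \cite{BCF}. We do not study the asymptotics of the final series as $t\to\infty$.

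The paper is organized in the following way. Section 2 collects facts on Whittaker functions and derives two integral identities. Section 3 constructs a finite rank approximation of $Z$. In Section 4 we introduce the Gaussian field and the determinants, and in Section 5 we pass to the limit. The endpoint distribution is computed in Section 6, where Theorem \ref{main} is our principal result.

\section{Whittaker functions and Whittaker diffusions}

\subsection{Whittaker functions}

For $x\in\R^n$ consider patterns $(x_{k,i})_{1\le i\le k\le n}$ with top row $x_{n,i}=x_i$. The $\mathfrak{gl}_n$-Whittaker function is given by Givental's integral \cite{Gi}
\begin{gather}\label{giv}
\Psi_\lambda(x)=\int\exp\Big\{\sum_{k=1}^n\lambda_k\Big(\sum_ix_{k,i}-\sum_ix_{k-1,i}\Big)-\mathcal V\Big\}\prod_{i\le k<n}dx_{k,i},\\
\mathcal V=\sum_{i\le k<n}\big(e^{x_{k,i}-x_{k+1,i}}+e^{x_{k+1,i+1}-x_{k,i}}\big).\nonumber
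\end{gather}
A scalar written in place of a vector stands for the constant vector. One has $\Psi_\lambda(x+r)=e^{r\sum\lambda_j}\Psi_\lambda(x)$, $\Psi_{\lambda+r}(x)=e^{r\sum x_j}\Psi_\lambda(x)$ and $\Psi_\lambda(x)=\Psi_{-\lambda}(x^*)$, where $x^*=(-x_n,\dots,-x_1)$. We shall use four known facts.

First, the Bump--Stade formula \cite{St} (see also \cite{GLO}, \cite{OSZ}) states that
\begin{equation}\label{stade}
\int_{\R^n}\Psi_\lambda\Psi_\nu\,e^{-e^{x_1}}dx=\int_{\R^n}\Psi_{-\lambda}\Psi_{-\nu}\,e^{-e^{-x_n}}dx=\prod_{i,j}\Gamma(\lambda_i+\nu_j),\qquad\Re(\lambda_i+\nu_j)>0 .
\end{equation}
Second, by the Plancherel theorem \cite{STS}, \cite{KL}, the transform $f\mapsto\int f\Psi_\nu dx$ is unitary from $L^2(\R^n)$ onto the symmetric functions in $L^2(i\R^n,\mu_n)$, where
\[
\mu_n(d\nu)=\frac{d\nu}{(2\pi i)^n\,n!\,\prod_{i\ne j}\Gamma(\nu_i-\nu_j)} .
\]
Third, define operators by $\mathcal A_i(w)=(w-\partial_{x_i})\mathcal A_{i+1}(w)+e^{x_{i+1}-x_i}\mathcal A_{i+2}(w)$, $\mathcal A_{n+1}=1$, $\mathcal A_{n+2}=0$. Put $\mathcal A=\mathcal A_1$ and $\mathcal B=e^{x_1}\mathcal A_2$. In our normalization the relations of \cite[Section 5]{KL} read
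\begin{equation}\label{qism}
\mathcal A(w)\Psi_\lambda=\prod_j(w-\lambda_j)\Psi_\lambda,\qquad\mathcal B(\lambda_j)\Psi_\lambda=\Psi_{\lambda+e_j}.
\end{equation}
Fourth, let $\Psi^{\mathfrak{so}}_\alpha$ be the $\mathfrak{so}_{2n+1}$-Whittaker function, for the Toda potential $\frac12e^{x_1}+\sum e^{x_{i+1}-x_i}$. The Ishii--Stade formula \cite{IS}, \cite{BZ} is
\begin{equation}\label{ishii}
\int_{\R^n}\Psi_\nu\Psi^{\mathfrak{so}}_\alpha\,dx=\frac{\prod_{i,j}\Gamma(\nu_i+\alpha_j)\Gamma(\nu_i-\alpha_j)}{\prod_{i<j}\Gamma(\nu_i+\nu_j)},\qquad\Re\nu_i>|\Re\alpha_j| .
\end{equation}

\subsection{Diffusions and two integral identities}

For real $\lambda$ let $x(s)$ be the diffusion with generator $\frac12\Delta+\nabla\log\Psi_\lambda\cdot\nabla$, started at $x$. Take a random pattern with top row $x$ and with density proportional to the integrand of \eqref{giv}, and put $z_j=e^{x_{n-j,1}}$. By O'Connell \cite[Section 9]{OC}, the process $e^{x_1(s)}$ has the law of
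\begin{equation}\label{oy}
\sum_{j=0}^{n-1}z_jY_j(s),\qquad Y_j(s)=\int\limits_{0=s_0<\dots<s_{j+1}=s}\ \prod_{l=0}^je^{B_{n-j+l}(s_{l+1})-B_{n-j+l}(s_l)}\,ds_1\cdots ds_j .
\end{equation}
Here $B$ is a Brownian motion with drift $\lambda$, independent of the pattern. From now on $\lambda=-a$ with a scalar $a>0$, and $\E_x$ is the corresponding expectation. Primes refer to an independent diffusion of rank $m$ with parameter $-a'<0$.

Let $\mathcal U$ be the Toda potential of a root system, and suppose that every term of $\mathcal U$ decays along the drift $\lambda$ of $B$. Baudoin and O'Connell \cite{BO} proved that $e^{\lambda\cdot x}\E\exp(-\int_0^\infty\mathcal U(x+B)ds)$ is a constant multiple of the Whittaker function. They also proved that the weight $\exp(-\int_0^\infty\mathcal U)$ turns $x+B$ into the associated diffusion. Splitting off one term of $\mathcal U$ for $\mathfrak{so}_{2n+1}$ and for $\mathfrak{gl}_{m+n}$, we get
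\begin{gather}
\Psi_{-a}(x)\,\E_x\exp\Big(-\frac12\int_0^\infty e^{x_1(s)}ds\Big)={\rm const}\cdot\Psi^{\mathfrak{so}}_a(x),\label{fk1}\\
R(x,x'):=\Psi_{-a}(x)\Psi_{-a'}(x')\,\E_x\E'_{x'}\exp\Big(-\int_0^\infty e^{x_1(s)+x_1'(s)}ds\Big)={\rm const}\cdot\Psi_{(a',-a)}(x'^*,x).\label{fk2}
\end{gather}
These hold first for parameters with distinct entries. They extend to equal entries because \eqref{oy} is continuous in the parameters.

For real $\nu_j>a$ let $\mathbb M_{a,\nu}$ be the law with density $\Psi_\nu\Psi_{-a}e^{-e^{x_1}}/\prod_j\Gamma(\nu_j-a)^n$.

\begin{lem}\label{small}
If $x$ has the law $\mathbb M_{a,a+\e}$, then all $z_j$ tend to $0$ in probability as $\e\downarrow0$.
\end{lem}
\pf The density is proportional to $\Psi_0^2\exp(\e\sum x_j-e^{x_1})$. Write both factors $\Psi_0$ as integrals over patterns. A common translation of all variables shows that $z_0=e^{x_1}$ is a Gamma variable with parameter $n\e$. Now translate all variables except $x_{j+1,1},\dots,x_{n,1}$ of the first pattern. The exponential terms that change are all multiplied by the same factor. Hence their sum is a Gamma variable with parameter $(n-1)\e$. This sum dominates $e^{x_{j,1}-x_{j+1,1}}$. $\Box$

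\medskip
Fix $c>0$ and real $\nu'_l>a'$, and let $Z'(s)=e^{x_1'(s)}$, where $x'(0)$ has the law $\mathbb M_{a',\nu'}$. Put
\[
g_1(x)=\E_x\exp\Big(-\frac12\int_0^\infty e^{x_1(s)-cs}ds\Big),\qquad g_2(x)=\E_x\E'\exp\Big(-e^{x_1}-\int_0^\infty e^{x_1(s)}Z'(s)ds\Big).
\]

\begin{prop}\label{transf}
For $\Re\nu_j>a$ one has $\int\Psi_\nu\Psi_{-a}\,g_i\,dx=\mathsf m_i(\nu)\prod_j\Gamma(\nu_j-a)^n$, where
\[
\mathsf m_1=\frac{\prod_j\Gamma(\nu_j+a+2c)^n}{\Gamma(2a+2c)^{n(n+1)/2}\prod_{i<j}\Gamma(\nu_i+\nu_j+2c)},\qquad\mathsf m_2=\prod_je^{\psi_2(\nu_j)-\psi_2(a)},
\]
and $\psi_2(z)=\sum_{l=1}^m\big(\log\Gamma(z+a')-\log\Gamma(z+\nu_l')\big)$.
\end{prop}
\pf It is enough to consider real $\nu$. We first prove the formulas up to factors independent of $\nu$. The process $x(s)-cs$ is the diffusion with parameter $-a-c$, and $\Psi_\nu\Psi_{-a}=\Psi_{\nu+c}\Psi_{-a-c}$. So the case of $g_1$ follows from \eqref{fk1} and \eqref{ishii}.

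For $g_2$ put $\Omega=\exp(-e^{x_1}-e^{x_1'})$ and $I(\nu)=\iint\Psi_\nu(x)\Psi_{\nu'}(x')\,\Omega R\,dx\,dx'$. By \eqref{fk2} and \eqref{qism} in rank $m+n$,
\[
\big[\mathcal A(-w)\mathcal A'(w)-\mathcal B(-w)\mathcal B'(w)\big]R=(a-w)^n(a'+w)^mR .
\]
Since $\Omega\mathcal A\Omega^{-1}=\mathcal A-\mathcal B$ and $\mathcal B$ commutes with $\Omega$, the function $\Omega R$ satisfies the same equation with the operator $\mathcal A\mathcal A'-\mathcal A\mathcal B'-\mathcal B\mathcal A'$. The transpose of this operator is
\[
(-1)^{n+m}\big[\mathcal A(w)\mathcal A'(-w)+\mathcal A(w)\mathcal B'(-w)+\mathcal B(w)\mathcal A'(-w)\big].
\]
Integrating by parts at $w=\nu_j$ and using \eqref{qism}, we find
\begin{equation}\label{rec}
I(\nu+e_j)\prod_l(\nu_j+\nu_l')=(\nu_j-a)^n(\nu_j+a')^m\,I(\nu).
\end{equation}
To justify the integration by parts, observe that derivatives and the coefficients $e^{x_{i+1}-x_i}$ only insert polynomials in the terms of $\mathcal V$ into \eqref{giv}. These are bounded by $Ce^{\mathcal V/2}$, and the translation $x_{k,i}\mapsto x_{k,i}+(k-2i)\log2$ halves $\mathcal V$. Also $R\le\Psi_{-a}\Psi_{-a'}$. Thus every term is bounded by $C\Omega^{1/2}$ times a translate of $\Psi_\nu\Psi_{-a}\Psi_{\nu'}\Psi_{-a'}$, and is integrable by \eqref{stade}.

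The claimed product $I_0$ also satisfies \eqref{rec}, so $\log(I/I_0)$ is periodic in $\nu_j$. By \eqref{giv}, $\log I$ is convex in $\nu_j$, while $\partial^2_{\nu_j}\log I_0\to0$ at $+\infty$. Therefore $\log(I/I_0)$ is convex and periodic, hence constant.

To fix the constants, divide the integrals by $\Gamma(\e)^{n^2}$ at $\nu=a+\e$ and let $\e\downarrow0$. As $\mathsf m_i(a)=1$, we must show that the limits are $1$. For $g_2$ this follows from Lemma \ref{small} and \eqref{oy}. The same lemma gives the lower bound for $g_1\ge e^{-e^{x_1}}g_1$. For the upper bound keep only the term $j=0$ in \eqref{oy}. This gives $g_1\le\E\exp(-e^{x_1}/\gamma)$, where $\gamma=2/\int_0^\infty e^{-cs}Y_0ds$ is a Gamma variable by Dufresne's identity. By \eqref{stade} the ratio is at most $\E\gamma^{n\e}\to1$. $\Box$

\section{Finite rank approximation}

Fix $t>0$ and put $b=\sqrt{2n/t}$, $a=b+\frac12$. Let $x$ have the law
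\[
\mathbb W_n(dx)=\Gamma(2a)^{-n^2}\Psi_{-a}(x)^2e^{-e^{-x_n}}dx .
\]
Run two conditionally independent diffusions $x^\pm$ from $x$, and set $Z_n(\pm s)=b^{2n}e^{x_1^\pm(s)}$ for $s\ge0$. For a function $Z$ on $\R$ we write $Z^\pm(s)=Z(\pm s)$. We regard $Z^\pm$ as points of the cone $\mathbb X$ of nonnegative elements of $L^1([0,\infty),ds+\delta_0)$.

We need a simple concentration property. Put $\pi_j(r)=e^{-r}r^j/j!$, so that $b^j\E Y_j(s)=\pi_j(bs)$. The ratio $\E Y_j^2/(\E Y_j)^2$ equals $\E e^{O_j}$, where $O_j\le s$ is the time during which two independent paths with $j$ uniform jump times in $[0,s]$ coincide. As $j\to\infty$, $O_j\to0$ in probability. Consequently, for each $s\ge0$,
\begin{equation}\label{conc}
\sum_j\E\big|b^jY_j(s)-\pi_j(bs)\big|\to0\qquad(b\to\infty),
\end{equation}
uniformly in the rank.

\begin{prop}\label{approx}
The pair $(Z_n^+,Z_n^-)$ converges in law to $(Z^+,Z^-)$ in $\mathbb X^2$.
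\end{prop}
\pf Let $\mathcal Z(i,j)$ be the partition function from $(1,1)$ to $(i,j)$ of the lattice polymer with inverse Gamma weights of parameter $2a$. By \cite{COSZ}, \cite{OSZ}, the geometric RSK image of the $n\times n$ array is a pair of patterns whose common top row has the law $\mathbb W_n$. Given this row, they are independent with the law used in \eqref{oy}. Their entries $e^{x_{k,1}}$ are $\mathcal Z(k,n)$ and $\mathcal Z(n,k)$. Thus we may take
\[
Z_n^\pm(s)=\sum_{j<n}\xi_j^\pm\,b^jY_j^\pm(s),\qquad\xi_j^+=b^{2n-j}\mathcal Z(n-j,n),\quad\xi_j^-=b^{2n-j}\mathcal Z(n,n-j).
\]
Here $\E\xi^\pm_j=b\binom{2n-2-j}{n-1}2^{1+j-2n}\le C$. Summing over $j$ gives $\E\int Z_n=1=\E\int Z$, and also $\E Z_n(0)\to\E Z(0)$.

The weights, divided by their mean, have variance $(2a-2)^{-1}\sim\sqrt{t/8n}$. By the intermediate disorder theorem (\cite{AKQ1}; see \cite{CN} for inverse Gamma weights), finitely many $\xi_j^\pm$ with $j/b\to s$ converge jointly in law to the corresponding $Z(\pm s)$. The means converge too, so $\E|\xi_j^\pm-\xi_{j'}^\pm|\to0$ when $j/b$ and $j'/b$ have the same limit. Together with \eqref{conc} this gives convergence of the finite-dimensional distributions of $Z_n$. Convergence of these distributions and of the mean $L^1$-norms implies convergence in law in $L^1$ \cite{CK}. $\Box$

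\medskip
Let $P$ be the law of $Z^+$. With $Z'$ as in Proposition \ref{transf}, put
\begin{equation}\label{test}
f_{a',\nu'}(Z)=\E'\exp\Big(-Z(0)-\int_0^\infty ZZ'\,ds\Big).
\end{equation}
Since $Z'$ is almost surely bounded, this is a bounded continuous function on $\mathbb X$.

\begin{lem}\label{total}
The functions \eqref{test}, for all $m$, $a'$ and $\nu'$, span a dense subspace of $L^2(P)$.
\end{lem}
\pf Let $h$ be orthogonal to them, and put $\sigma(dZ)=\bar h\,e^{-Z(0)}P(dZ)$. Fix $m$ and $a'$. The function
\[
\Phi(z)=\int\E'\exp\Big(-\sum_{j<m}z_j\int_0^\infty ZY_j'\,ds\Big)\sigma(dZ)
\]
is bounded and continuous on $[0,\infty)^m$. Its average $g(x')$ over patterns with top row $x'$ satisfies $\int\Psi_{\nu'}\Psi_{-a'}e^{-e^{x_1'}}g\,dx'=0$ for real $\nu'_l>a'$, hence for $\Re\nu_l'>a'$. By the Plancherel theorem $g=0$ almost everywhere.

Perform the integration over the pattern one diagonal $(x_{k,i})_{i\le k<m}$ at a time, for $i=1,\dots,m-1$. The $i$-th diagonal interacts with the next one only through $\prod_k\exp(-e^{x_{k+1,i+1}}e^{-x_{k,i}})$. So each step is a multiplication by a positive function followed by a Laplace transform in the variables $e^{-x_{k,i}}$. Each step is injective, and therefore $\Phi=0$.

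Now let $\varphi\ge0$ be continuous with compact support. Take $a'=b'+\frac12$ and $z_j=b'^j\varphi(j/b')$, and let $b'$ and $m/b'$ tend to infinity. By \eqref{conc}, $\int\exp(-\int Z\varphi)\,\sigma(dZ)=0$. These Laplace functionals determine a finite measure on continuous paths, so $h=0$. $\Box$

\section{Gaussian field and dual Baxter operator}

\subsection{The field}

Let $\HH=\{\Re z>0\}$ and $\ell(z)=2+|z|+1/\Re z$. For $U,V\in\HH^k$ and a function $\psi$ on $\HH$ write
\[
\psi(U;V)=\sum_j\big(\psi(u_j)-\psi(v_j)\big),\qquad A(s)=\sum_j\big(e^{-su_j}-e^{-sv_j}\big).
\]
With a standard real Brownian motion $B$, define a random holomorphic function on $\HH$ by
\[
\chi(z)=\int_0^\infty\frac{e^{-sz}-e^{-s}}{\sqrt{s(1-e^{-s})}}\,dB(s).
\]
Put $\phi=(\chi_1+i\chi_2)/\sqrt2$, where $\chi,\chi_1,\chi_2$ are independent copies. By Malmst\'en's formula,
\begin{equation}\label{cov}
\E\,\phi(U;V)\overline{\phi(U';V')}=\int_0^\infty\frac{A\overline{A'}\,ds}{s(1-e^{-s})}=\sum_{i,j}\log\frac{\Gamma(u_i+\bar u_j')\Gamma(v_i+\bar v_j')}{\Gamma(u_i+\bar v_j')\Gamma(v_i+\bar u_j')} .
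\end{equation}
We denote $N(U;V)=\E|e^{\phi(U;V)}|^2$.

\begin{lem}\label{growth}
For each $\e>0$ there are a number $M$ and an almost surely finite $C$ such that $|\chi(z)-\chi(w)|\le\e|z-w|+M\log(\ell(z)\ell(w))+C$ on $\HH^2$.
\end{lem}
\pf Splitting the variance integral at $s=1$ gives $\E|\chi(z)-\chi(w)|^2\le C_0(|z-w|+\log\ell(z)\ell(w))$. Hence for $r=\e/C_0$ and $\theta\in\{\pm1,\pm i\}$ the function
\[
\big|e^{r\theta(\chi(z)-\chi(w))}\big|\,e^{-r\e|z-w|/2}\,(\ell(z)\ell(w))^{-3-r\e}
\]
has an integral over $\HH^2$ of finite mean. Apply the mean value inequality on the discs of radii $1/2\ell(z)$ and $1/2\ell(w)$, and take logarithms. $\Box$

\begin{de}
A holomorphic function $\psi$ on $\HH$ has slope $\theta$ with exponent $M$ if, for some $C$,
\[
|\Re(\psi(z)-\psi(w))|\le\theta|z-w|+M\log(\ell(z)\ell(w))+C\qquad\text{whenever }|\Re(z-w)|\le1 .
\]
\end{de}
Thus $\phi$ and $\psi_2$ have every positive slope. By Stirling's formula, the function
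\[
\psi_1(z)=\tfrac12\log\Gamma(2z+2c)+i\chi(z+c)
\]
has every slope larger than $\pi/2$. In all cases the exponent is nonrandom. A Gaussian integration gives
\begin{equation}\label{typeB}
\E\,e^{\psi_1(U;V)}=\mathsf B_c(U;V):=\frac{\prod_{i,j}\Gamma(u_i+v_j+2c)}{\prod_{i<j}\Gamma(u_i+u_j+2c)\prod_{i\le j}\Gamma(v_i+v_j+2c)} .
\end{equation}
In particular $\mathsf m_1(\nu)=\E e^{\psi_1(\nu;a)}$.

By \eqref{stade} and \eqref{cov}, the correspondence
\[
h_\nu=\frac{\Psi_{-\nu}}{\Psi_{-a}}\ \longmapsto\ e^{\phi(\nu;a)}\prod_j\frac{\Gamma(\nu_j+a)^n}{\Gamma(2a)^n},\qquad\nu\in\HH^n,
\]
preserves scalar products from $L^2(\mathbb W_n)$ to the space $L^2(\phi)$ of square integrable functions of $\phi$. Extend it to the closed span of the $h_\nu$, and by zero to its complement. For a bounded function $f$ on $\mathbb X$ let $J_nf$ be the image of $\E[f(Z_n^+)|x]$. Then $J_n1=1$ and $\|J_nf\|^2\le\E|f(Z_n^+)|^2$. If $\E[f(Z^+_n)|x]$ lies in the closed span, then conditional independence gives
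\begin{equation}\label{isoN}
\E\,J_nf\,\overline{J_ng}=\E\,f(Z_n^+)\overline{g(Z_n^-)} .
\end{equation}

\subsection{Dual Baxter operator and Fredholm determinants}

The dual Baxter operator \cite{GLO} has the kernel $\prod_{i,j}\Gamma(\nu_i-a_j)\prod_j\kappa^{a_j-\nu_j}$ with respect to $\mu_n$. For $\beta>0$ and $\psi$ of slope $2$, put $F(z)=\Gamma(a+z)^n(\beta b^{2n})^{-z}e^{\psi(z)}$ and
\begin{equation}\label{bax}
D_n(\beta;\psi)=\int_{(d+i\R)^n}\prod_{i,j}\Gamma(\nu_i-a_j)\prod_j\frac{F(\nu_j)}{F(a_j)}\,\mu_n(d\nu),\qquad a_1=\dots=a_n=a<d .
\end{equation}

\begin{prop}\label{Jn}
Let $f_{\beta,c}(Z)=\exp(-\frac\beta2\int_0^\infty e^{-cs}Z(s)ds)$ with $\beta,c>0$. Then \eqref{isoN} holds for $f=f_{a',\nu'}$ and $f=f_{\beta,c}$, and almost surely
\[
J_nf_{a',\nu'}=D_n(1;\phi+\psi_2),\qquad J_nf_{\beta,c}=\E_\chi D_n(\beta;\phi+\psi_1).
\]
\end{prop}
\pf In both cases $g=\E[f|x]$ equals $g_i(x+\log\kappa)$ with $\kappa=\beta b^{2n}$, where $\beta=1$ for $i=2$. The function $g\Psi_{-a}e^{d\sum x_j}$ is in $L^2(\R^n)$, since its square is at most $g\Psi_{-a}\Psi_{2d-a}$. Proposition \ref{transf} and the Plancherel theorem give
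\[
g=\int_{(d+i\R)^n}h_\nu\,\mathsf m_i(\nu)\prod_j\Gamma(\nu_j-a)^n\kappa^{a-\nu_j}\,\mu_n(d\nu).
\]
This integral converges in the norm of $L^2(\mathbb W_n)$. Indeed, $\mathsf m_i$ is polynomially bounded. By \eqref{stade} and Stirling's formula, $\|h_\nu\|\,|\prod_j\Gamma(\nu_j-a)^n\mu_n|$ is at most a polynomial times $e^{-\frac\pi2\sum|\nu_j|}$. Now apply the isometry under the integral. The expectation in $\mathsf m_1=\E e^{\psi_1(\nu;a)}$ can be taken outside by the same bound, because $\E|e^{i\chi(\nu+c;a+c)}|\le N(\nu;a)^{1/2}$ and $\phi$ has arbitrarily small slope. $\Box$

\medskip
Fix $0<\delta\le1/8$ and let $\mathcal C_k=\{\frac{\delta}{2k(1+p^2)}+ip:\ p\in\R\}$. All contours are oriented upwards. Put
\[
\mathsf C=\det\Big[\frac1{v_i-u_j}\Big],\qquad\mathsf S=\det\Big[\frac\pi{\sin\pi(v_i-u_j)}\Big],\qquad G_n(z)=b^{2nz}\frac{\Gamma(a-z)^n}{\Gamma(a+z)^n}.
\]

\begin{prop}\label{fred}
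If $\psi$ has slope $2$ with exponent $M$ and $n\delta\ge4M+4$, then
\begin{equation}\label{series}
D_n(\beta;\psi)=\sum_{k\ge0}\frac{(-1)^k}{k!^2}\int_{(\delta+i\R)^k}\int_{\mathcal C_k^k}\mathsf C\,\mathsf S\,e^{\psi(U;V)}\prod_j\frac{\beta^{v_j}G_n(v_j)}{\beta^{u_j}G_n(u_j)}\,\frac{du_j\,dv_j}{(2\pi i)^2}.
\end{equation}
\end{prop}
\pf Keep $F$ fixed and let the $a_j$ in \eqref{bax} vary in $\delta<\Re a_j<d$. In \eqref{series} replace $\beta^zG_ne^{-\psi}$ by $H(z)=\prod_j\Gamma(a_j-z)/F(z)$. For $0<\Re u\le\delta/2$ and $\Re v=\delta$, Stirling's formula gives
\[
\Big|\frac{H(v)}{H(u)\sin\pi(v-u)}\Big|\le C(\Re u)^{-M}(1+|v|)^{2M-n\delta}e^{-|u-v|}.
\]
So in each term $\mathcal C_k$ can be moved to the line $\Re u=\delta/2$. Let $\mathcal H$ be the Hardy space of $\Re z>\delta/2$, and set
\[
\Pi f(v)=\int_{\delta/2+i\R}\frac{f(u)}{v-u}\frac{du}{2\pi i},\qquad Lf(u)=\int_{\delta+i\R}\frac{\pi H(v)f(v)}{H(u)\sin\pi(v-u)}\frac{dv}{2\pi i}.
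\]
The kernels of $v^{-1}\Pi$ and $Lv$ are square integrable. Hence $\Pi L$ is of trace class on $\mathcal H$, and the series is $\det(1-\Pi L)$. Both sides are holomorphic in the $a_j$, so we may assume that the $a_j$ are distinct points of $(\delta,1)$.

Then $\mathsf g(z)=H(z+1)/H(z)$ is holomorphic and $O(|z|^{2M-2n})$ in $\Re z\ge\delta/2$. The operator $Tf(z)=\mathsf g(z)f(z+1)$ on $\mathcal H$ is a product of two Hilbert--Schmidt operators, each a shift by $1/2$ with a decaying coefficient. Its spectral radius is zero, since $\sup_{\Re z\ge l}|\mathsf g|\to0$. Therefore $\det(1+T)=1$.

Move the contour in $Lf$ to $+\infty$; the remainder vanishes by the same decay of $\mathsf g$. The residues at $v=u+l$, $l\ge1$, and at $v=a_j+l$, $l\ge0$, give
\[
f-Lf=\tilde f-\sum_j\tilde f(a_j)\,\omega_j,\qquad\tilde f=(1+T)^{-1}f,\qquad\omega_j(u)=\frac{\pi r_j}{H(u)\sin\pi(u-a_j)},
\]
where $r_j=\operatorname{Res}_{a_j}H=-\prod_{i\ne j}\Gamma(a_i-a_j)/F(a_j)$. The functions $\omega_j$ are holomorphic in $\HH$, decay exponentially on vertical lines, and satisfy $\omega_j(a_i)=\delta_{ij}$. It follows that
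\[
\det(1-\Pi L)=\det\big[\delta_{ij}-\Pi\omega_j(a_i)\big]=\det\Big[\int_{d+i\R}\frac{\omega_j(\nu)}{\nu-a_i}\frac{d\nu}{2\pi i}\Big].
\]
Apply Andr\'eief's identity and evaluate the rational and trigonometric Cauchy determinants. Since $\Gamma(z)\Gamma(-z)=-\pi/(z\sin\pi z)$, the result is \eqref{bax}. $\Box$

\section{Free field representation}

\subsection{Estimates}

Write $u_j=\eta_j+ip_j$ and $v_j=\delta+iq_j$, with the $p_j$ and the $q_j$ in increasing order. Put
\begin{gather*}
A_0(s)=\sum_j(e^{-isp_j}-e^{-isq_j}),\qquad K(Y)=\int_0^\infty\frac{|Y(s)|^2ds}{s(e^s-1)},\qquad\mathcal E=\sum_{i,j}\frac{4\delta^2}{4\delta^2+(q_i-q_j)^2},\\
W=\sum_j|p_j-q_j|,\qquad W_0=\Big|\sum_j(|q_j|-|p_j|)\Big|\le W,\qquad\vartheta=\sum_j\big(1_{[p_j,\infty)}-1_{[q_j,\infty)}\big).
\end{gather*}
Note that $\|\vartheta\|_1=W$. Let $\rho$ be the centered Gaussian density of variance $9$.

\begin{lem}\label{energy}
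For all configurations,
\begin{equation}\label{en0}
K(A_0)\ge3\|\rho*\vartheta\|_2^2\ge3W-Ck,\qquad K(\Re A_0)\ge\tfrac32W_0-Ck .
\end{equation}
If $\delta$ is a sufficiently small absolute constant and $0<\eta_j\le\delta/2k$, then
\begin{equation}\label{en1}
|\mathsf{CS}|N^{1/2}\le\mathsf M\,e^{-\frac25K(A_0)},\qquad|\mathsf{CS}|N^{1/2}e^{-\frac12K(\Re A)}\le\mathsf M\,e^{-\frac25K(A_0)-\frac25K(\Re A_0)},
\end{equation}
where $\mathsf M=(Ck)^ke^{-\mathcal E/8}\prod_j\eta_j^{-1/2}$.
\end{lem}
\pf We have $|\hat\vartheta(s)|=|A_0|/s$ and $s/(e^s-1)\ge e^{-s}\ge\frac3\pi e^{-9s^2}$, so the first inequality follows from Parseval's identity. For an integer $l$ and real $r$ one has $r^2\ge|l|-2|r-l|$. Since $\vartheta$ is integer valued and $\|\rho*\vartheta-\vartheta\|_1\le Ck$, the second inequality follows. Applying both to the $2k$ pairs $(\pm p_j,\pm q_j)$ gives $K(2\Re A_0)\ge6W_0-Ck$.

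By Cauchy's formulas and Malmst\'en's formula,
\[
\frac{\mathsf S}{\mathsf C}=\exp\Big(-\int_0^\infty\frac{A(s)A(-s)}{s(e^s-1)}ds\Big),\qquad N=N_0\,e^{K(A)},\qquad N_0=\prod_{i,j}\frac{|u_i+\bar v_j|^2}{(u_i+\bar u_j)(v_i+\bar v_j)}.
\]
Furthermore $|\mathsf C|\le k!(2/\delta)^k$, and
\[
|\mathsf C|^2N_0=\prod_j\frac1{4\delta\eta_j}\prod_{i<j}\Big|\frac{u_i-u_j}{u_i+\bar u_j}\Big|^2\Big|\frac{v_i-v_j}{v_i+\bar v_j}\Big|^2\prod_{i,j}\Big(1+\frac{4\delta\eta_i}{|u_i-v_j|^2}\Big)\le C^ke^{-\mathcal E/2}\prod_j\eta_j^{-1}.
\]
Write $A(s)=A_0+Y_+$ and $\overline{A(-s)}=A_0+Y_-$. With $Q=\sum_je^{-isq_j}$ we have $|Y_\pm|\le\delta se^{\delta s}(|Q|+1)$, and therefore
\[
K(Y_\pm)\le2\delta^2\int_0^\infty e^{-2\delta s}(|Q|^2+1)\,ds=\delta(\mathcal E+1).
\]
Finally, with an absolute constant $C_1$,
\begin{gather*}
\tfrac12|A(s)|^2-\Re\big(A(s)A(-s)\big)\le-\tfrac25|A_0|^2+C_1(|Y_+|^2+|Y_-|^2),\\
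-\tfrac12(\Re A)^2\le-\tfrac25(\Re A_0)^2+C_1|Y_+|^2 .
\end{gather*}
This proves \eqref{en1} when $3C_1\delta\le1/8$. $\Box$

\medskip
From now on $\delta$ is fixed as in the lemma. By Stirling's formula, locally uniformly,
\[
G_n(z)\to G(z):=\exp\Big(\frac{tz^3}6-\frac{tz}{24}\Big).
\]
We also need bounds on the contours. For $r>1$ the difference $\Re\frac{\Gamma'}\Gamma(r+ip)-\frac{\Gamma'}\Gamma(r)$ lies between $\frac12\log(1+p^2/r^2)$ and $\frac12\log(1+p^2/(r-1)^2)$. Integrating from the imaginary axis, where $|G_n|=1$, we get for $0\le\eta\le1$ and $a>2$
\[
\Big(1+\frac{p^2}{(a-2)^2}\Big)^{-n\eta}\le\frac{|G_n(\eta+ip)|}{G_n(\eta)}\le\Big(1+\frac{p^2}{(a+1)^2}\Big)^{-n\eta}.
\]
Since $a^2\sim2n/t$, the function $1/G_n$ is bounded on $\mathcal C_k$ uniformly in $k$ and large $n$. Moreover, for every $l$ one has $|G_n(\delta+iq)|\le C_l(1+|q|)^{-l}$ for all $n\ge n_0(l)$.

\begin{prop}\label{dom}
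Let $\psi$ have slope $1/10$ with exponent $M$, and let $w=N^{1/2}$ or $w=\E|e^{\psi_1(U;V)}|$. Replace the integrand of \eqref{series} by $w$ times the supremum of its modulus over $n\ge n_0$. The resulting series converges for some $n_0$ depending only on $M$, $c$ and $t$.
\end{prop}
\pf We have
\[
\E|e^{i\chi(U+c;V+c)}|=\exp\Big(\frac12\int_0^\infty\frac{e^{-2cs}(\Im A)^2}{s(1-e^{-s})}ds\Big)\le N^{1/2}e^{-\frac12K(\Re A)} .
\]
The Gamma-functions in $\psi_1$ contribute at most $e^{\pi W_0/2}$ times power factors. Since $\frac65+\frac35-\frac\pi2>\frac15$, Lemma \ref{energy} leaves a factor $e^{-W/5}$ for either choice of $w$. We now include $\psi$ and use $1+|p_j|\le(1+|q_j|)(1+|p_j-q_j|)$. The integrand is then at most
\[
(C_lk)^{M'k}\,e^{-\mathcal E/8-W/20}\prod_j(1+|q_j|)^{-l-2},
\]
where $M'$ does not depend on $l$, and $l$ can be made arbitrarily large by the choice of $n_0$.

If at least half of the $|q_j|$ exceed $\sqrt k$, then $\prod(1+|q_j|)^{-l}\le k^{-lk/4}$. Otherwise, counting pairs in unit intervals gives $\mathcal E\ge c_0k^{3/2}$ with $c_0>0$. The remaining factors have an integral at most $C^k$ over ordered configurations. It suffices to take $l>4M'$. $\Box$

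\subsection{Passage to the limit}

\begin{te}\label{iso}
There is a contraction $J:L^2(P)\to L^2(\phi)$ with $J1=1$ such that
\begin{equation}\label{isom}
\E\,f(Z^+)\overline{g(Z^-)}=\E\,Jf\,\overline{Jg}\qquad\text{for all }f,g\in L^2(P).
\end{equation}
For $\beta,c>0$, the vector $Jf_{\beta,c}$ is given almost surely by the right-hand side of \eqref{series}, with $G_n$ replaced by $G$ and $e^{\psi(U;V)}$ replaced by $\mathsf B_c(U;V)e^{\phi(U;V)}$.
\end{te}
\pf By Propositions \ref{Jn}, \ref{fred} and \ref{dom} with $\psi=\psi_2$ and $w=N^{1/2}$, the sequence $J_nf$ converges in $L^2(\phi)$ for every $f$ in the span of the functions \eqref{test}. For bounded continuous $f$ and $f'$, Proposition \ref{approx} gives
\[
\limsup_n\|J_nf-J_nf'\|\le\|f-f'\|_{L^2(P)} .
\]
By Lemma \ref{total}, $J_nf$ is therefore a Cauchy sequence for every bounded continuous $f$. Its limit defines a contraction $J$. Identity \eqref{isoN} passes to the limit on the span of \eqref{test}, and \eqref{isom} follows by density.

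Finally, fix $\phi$ and apply Proposition \ref{dom} with $\psi=\phi$ and $w=\E|e^{\psi_1(U;V)}|$. It allows us to compute $\E_\chi D_n(\beta;\phi+\psi_1)$ term by term using \eqref{typeB}, and then to let $n\to\infty$. $\Box$

\section{Endpoint distribution}

Let $p_t$ be the heat kernel. The process $\tilde Z(y)=Z(y)/p_t(y)$ is stationary \cite{ACQ} and has a symmetric law. Consider
\[
\mathcal L_y(\zeta_+,\zeta_-)=\E\exp\Big(-\zeta_+\int_y^\infty Z(s)ds-\zeta_-\int_{-\infty}^yZ(s)ds\Big),
\]
and put $F_{\zeta,y}=\exp(-\zeta\int_0^\infty p_t(y+s)\tilde Z(s)ds)$. By stationarity and \eqref{isom},
\begin{equation}\label{pair}
\mathcal L_y(\zeta_+,\zeta_-)=\E\,JF_{\zeta_+,y}\,\overline{JF_{\zeta_-,-y}} .
\end{equation}
One has $F_{\zeta,y}=f_{\beta,c}$ with
\begin{equation}\label{par}
\beta=2\zeta e^{-y^2/2t},\qquad c=y/t .
\end{equation}
Theorem \ref{iso} thus computes at most one of the two vectors in \eqref{pair}, the one with $c>0$. We now extend its formula to all real $c$.

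\begin{de}\label{defI}
Let $f$ be a holomorphic function of $(U,V)\in\HH^{2k}$, given for every $k\ge0$. With $\beta,c$ as in \eqref{par}, $\mathsf B_c$ as in \eqref{typeB} and $\lambda>\max(0,-2c)$, put
\begin{multline}\label{I}
\mathcal I_{\zeta,y}[f]=\sum_{k\ge0}\frac{(-1)^k}{k!^2}\int_{(\lambda+i\R)^k}\frac{dV}{(2\pi i)^k}\int_{\mathcal C_V^k}\frac{dU}{(2\pi i)^k}\,\det\Big[\frac1{v_i-u_j}\Big]\det\Big[\frac\pi{\sin\pi(v_i-u_j)}\Big]\\
\times\mathsf B_c(U;V)\,f(U,V)\prod_j(\beta e^{-t/24})^{v_j-u_j}e^{t(v_j^3-u_j^3)/6}.
\end{multline}
Here $\mathcal C_V$ runs upwards in the strip $0<\Re u<\lambda$, has all the points $v_j-1,v_j-2,\dots$ on its left, and coincides with $\mathcal C_k$ near infinity.
\end{de}
We call $f$ moderate if, for every $\e>0$ and every strip $0<\Re z\le\lambda$, there are $C$ and $M$ independent of $k$ such that $|f|\le C\prod_{z\in U\cup V}\ell(z)^Me^{\e|z|}$ on the strip.

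For such $f$ the terms of \eqref{I} do not depend on $\lambda$. Indeed, the inner integral is holomorphic in $V$ as long as $|\Re(v_i-v_j)|<1$ and $\Re v_j>\max(0,-2c)$. Move $\mathcal C_V$ to a curve $\Re u=\eta/(1+p^2)$ avoiding the poles, and collect the residues at $u=v_j-l$. Each $v_j$ then carries a factor $G(v_j)$ or $G(v_j)/G(v_j-l)$ with Gaussian decay, and all other factors grow at most exponentially in $V$. In particular, for $y>0$ we may take $\lambda=\delta$, and Theorem \ref{iso} states that
\begin{equation}\label{JF}
JF_{\zeta,y}=\mathcal I_{\zeta,y}\big[e^{\phi(U;V)}\big].
\end{equation}

\begin{prop}\label{conv}
Let $f$ be moderate and $y_0\in\R$. For $y$ in a complex neighborhood of $y_0$, the $k$-th term of \eqref{I} is at most $Ce^{-c_0k^{5/3}}$ in modulus, with $c_0>0$. In particular $\mathcal I_{\zeta,y}[f]$ is real analytic in $y$.
\end{prop}
\pf Take $\lambda=\sigma+\delta$ with an integer $\sigma>2|c|+1$, and write $p_j=\Im u_j$, $q_j=\Im v_j$. Choose $L\in[k^{8/15},k^{8/15}+1]$ at distance at least $1/4k$ from all $|q_j|$. Deform $\mathcal C_V$ to the contour made of the segment $\sigma+\delta/2k+i[-L,L]$, the parts of $\mathcal C_k$ with $|p|\ge L$, and two horizontal segments joining them.

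This produces residues at the points $v_j-l$ with $|q_j|>L$ and $1\le l\le\sigma$. A residue replaces $\mathsf S$ by a minor, so each $v_j$ is used at most once. There are at most $(\sigma k+1)^k$ resulting integrals. We bound the modulus of each integrand. Call a point $u_i$ exceptional if it is not on the vertical segment, and call $v_j$ exceptional if it is used in a residue. Let $r$ be the number of exceptional $u_i$.

Put $\gamma=t\delta/8$ and $\varphi(p)=\frac t2(\sigma+\frac34\delta)\min(p^2,L^2)$. Since $|G(\eta+ip)|=G(\eta)e^{-t\eta p^2/2}$, we have
\begin{equation}\label{one}
\prod_j\Big|\frac{G(v_j)}{G(u_j)}\Big|\le C^k\exp\Big(\sum_j\big(\varphi(p_j)-\varphi(q_j)\big)-\gamma\sum_jq_j^2-\gamma rL^2\Big).
\end{equation}

Next we form a reference configuration. Move the exceptional $u_i$ to the line $\Re u=\sigma+\delta/2k$. Then displace each exceptional point vertically by at most $1$, so that it is at distance at least $1/k$ from the other points of its line. The product $\mathsf{CS}\mathsf B_c$ consists of factors attached to pairs of points $z,z'$. By Stirling's formula and the choice of $L$, a factor involving an exceptional point exceeds its reference value at most $(k(2+|z|)(2+|z'|))^M$ times. The sine factors removed by a residue cancel in pairs in the reference configuration, up to the same error, because the two points involved have heights differing by at most $2$.

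Using $\log(2+|z|)\le\e|z|/k+C_\e\log2k$, we see that the passage to the reference configuration costs at most
\[
\exp\Big(C_\e rk\log2k+C\e\sum_j(|p_j|+|q_j|)\Big).
\]
As $L^2\ge k^{16/15}$, the first term is absorbed by $\gamma rL^2$ in \eqref{one}, up to a constant. So is the change $O(rL)$ in the sum of the values of $\varphi$. From here on $p_j,q_j$ refer to the reference configuration.

After translation by $-\sigma$ this configuration is of the kind considered in Lemma \ref{energy}. The translation does not change $\mathsf{CS}$. By \eqref{typeB} and $\sigma+\Re c>0$, the factor $|\mathsf B_c|$ is at most $\prod_jC(1+|p_j|)^Me^{C|q_j|}$ times $N^{1/2}$ of the translated configuration. Also
\[
\sum_j\big(\varphi(p_j)-\varphi(q_j)\big)\le\|\varphi'\|_2\|\rho*\vartheta\|_2+CkL\le\tfrac15K(A_0)+Ck^{8/5}.
\]
Combine these bounds with \eqref{en0}, \eqref{en1} and $\sum|p_j|\le W+\sum|q_j|$. For small $\e$ and $|\arg\beta|$, the integrand is at most
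\[
\exp\Big(Ck^{8/5}-c_1\Big(\mathcal E+\sum_jq_j^2+\sum_j|p_j|\Big)\Big),\qquad c_1>0 .
\]
If half of the $|q_j|$ exceed $k^{1/3}$, then $\sum q_j^2\ge k^{5/3}/2$. Otherwise $\mathcal E\ge c_2k^{5/3}$ with $c_2>0$. Since $8/5<5/3$, integration completes the proof. $\Box$

\begin{lem}\label{anal}
Formula \eqref{JF} holds almost surely for every real $y$.
\end{lem}
\pf By Lemma \ref{growth}, $e^{\phi(U;V)}$ is almost surely moderate, so the right-hand side is real analytic in $y$. A real analytic function with values in $L^2(\phi)$ has a version with real analytic paths. Hence it suffices to show that $y\mapsto JF_{\zeta,y}$ is real analytic.

By \eqref{isom} the stationary process $\tilde Z$ is reflection positive. Translations by $h\ge0$ therefore induce a semigroup of self-adjoint contractions $T_h$ on the closure of the range of $J$ \cite[Section 6.1]{GJ}. It extends holomorphically to contractions for $\Re h>0$. For $\Re\alpha>0$, multiplication by $g=e^{-\alpha\tilde Z(0)}$ also induces a contraction $M_\alpha$, holomorphic in $\alpha$. Indeed, \eqref{isom} gives $\|Jf\|^2-\|J(gf)\|^2=\|J(\sqrt{1-|g|^2}f)\|^2$.

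Fix $y_0<y_1$. For real $y$ near $y_0$, approximation by Riemann sums gives
\[
JF_{\zeta,y}=\lim_{l\to\infty}M_{\alpha_0}T_h\cdots M_{\alpha_{l-1}}T_h\,JF_{\zeta,y_1},\qquad h=\frac{y_1-y}l,\quad\alpha_j=\zeta h\,p_t(y+jh).
\]
In a complex neighborhood of $y_0$ independent of $l$, the numbers $h$ and $\alpha_j$ have positive real parts. There the vectors under the limit are holomorphic and have norm at most $1$. Vitali's theorem applies. $\Box$

\medskip
We can now remove the field from the answer. For $s\in(0,\infty)^m$ put
\[
\Xi_m(\zeta,y\,|\,s)=\mathcal I_{\zeta,y}\Big[\prod_{l=1}^m\sum_j\big(e^{-s_lu_j}-e^{-s_lv_j}\big)\Big].
\]

\begin{te}\label{main}
For all $t>0$, $y\in\R$ and $\zeta_+,\zeta_->0$,
\begin{multline}\label{answer}
\E\exp\Big(-\zeta_+\int_y^\infty Z(t,x)\,dx-\zeta_-\int_{-\infty}^yZ(t,x)\,dx\Big)\\
=\sum_{m\ge0}\frac1{m!}\int_{(0,\infty)^m}\Xi_m(\zeta_+,y\,|\,s)\,\overline{\Xi_m(\zeta_-,-y\,|\,s)}\prod_{l=1}^m\frac{ds_l}{s_l(1-e^{-s_l})}.
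\end{multline}
The sum and the integrals in \eqref{answer}, and the series defining $\Xi_m$, converge absolutely.
\end{te}
\pf Almost surely $e^{\tau\phi(U;V)}$ is moderate, uniformly for bounded complex $\tau$. By Proposition \ref{conv}, $\mathcal I_{\zeta,y}[e^{\tau\phi(U;V)}]$ is an entire function of $\tau$, with Taylor coefficients $\mathcal I_{\zeta,y}[\phi(U;V)^m]/m!$. The rotations $\phi\mapsto e^{i\theta}\phi$ act unitarily on $L^2(\phi)$. By Lemma \ref{anal} these Taylor coefficients are the Fourier components of $JF_{\zeta,y}$ under this action. They are thus orthogonal, and their sum converges to $JF_{\zeta,y}$ in $L^2(\phi)$.

By Wick's formula and \eqref{cov},
\[
\E\,\phi(U;V)^m\,\overline{\phi(U';V')^m}=m!\Big(\int_0^\infty\frac{A\overline{A'}\,ds}{s(1-e^{-s})}\Big)^m .
\]
The $L^2$-norm of $\phi(U;V)^m$ is at most $C_m\prod_z\ell(z)^m$. The proof of Proposition \ref{conv} bounds the integrands in modulus, on contours that do not depend on $f$. So Fubini's theorem applies, and \eqref{pair} becomes \eqref{answer}. The same computation gives
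\[
\sum_{m\ge0}\frac1{m!}\int|\Xi_m(\zeta,y\,|\,s)|^2\prod_l\frac{ds_l}{s_l(1-e^{-s_l})}=\|JF_{\zeta,y}\|^2\le1,
\]
and absolute convergence follows from the Cauchy--Schwarz inequality. $\Box$

\begin{cor}
Let $X_t$ be the endpoint of the polymer, let $\varrho_y=\int_y^\infty Z\big/\int_\R Z$ be the probability of $X_t>y$ for a given noise, and let $\mathcal L_y$ be the series \eqref{answer}. Then, for $r>0$,
\begin{gather*}
\mathbb P(X_t>y)=\E\varrho_y=-\int_0^\infty\frac{\partial\mathcal L_y}{\partial\zeta_+}(\zeta,\zeta)\,d\zeta,\\
\E\log(1+r\varrho_y)=\int_0^\infty\big[\mathcal L_y(\zeta,\zeta)-\mathcal L_y((1+r)\zeta,\zeta)\big]\frac{d\zeta}\zeta .
\end{gather*}
\end{cor}
\pf Use $1/S=\int_0^\infty e^{-\zeta S}d\zeta$ with $S=\int_\R Z$, and Frullani's integral. $\Box$

\medskip
The second formula generates all moments of the bounded variable $\varrho_y$ and so determines its law. Finally, pairing $JF_{\zeta,y}$ with $J1=1$ gives $\E\exp(-\zeta\int_y^\infty Z)=\mathcal I_{\zeta,y}[1]$. Thus the term $m=0$ of \eqref{answer} is the product of the two marginal Laplace transforms, and the terms with $m\ge1$ describe the dependence between the half-lines.

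\end{document}
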